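\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\QQ}{\mathsf Q}
\newcommand{\ba}{\mathbf a}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks

\begin{document}

\title[Smooth and H\"older forces in scalar conservation laws]{Optimal regularity for scalar conservation laws with a smooth force, and its failure for H\"older forces}
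\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider bounded entropy solutions to scalar conservation laws in any dimension, with a smooth time-dependent flux that is non-degenerate of order $k$. For every smooth force, which may depend on the solution, we prove that they belong to $W^{s,k}_{loc}$ for all $s<1/k$. This is the optimal order of differentiability, conjectured by Lions, Perthame and Tadmor for the unforced equation. In dimension two and higher we show that it is destroyed by steady H\"older forces of any exponent below one, even when the force is smoother than the regularity in question. It also fails for a planar system with polynomial fluxes and linear zero-order coupling. The regularity proof uses the dissipation in Kruzhkov's inequality between a solution and its translates. The counterexamples are made of corrugated shocks.
\end{abstract}

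\maketitle

\section{Introduction}

We study bounded entropy solutions of
\begin{equation}\label{eq:scl}
\partial_tu+\dv A(t,u)=S(t,x,u)\quad\text{in an open set }\Omega\subset\R\times\R^n,
\end{equation}
where $A\in C^\infty(\R^2;\R^n)$. Nothing is assumed about initial data. We ask how many derivatives the nonlinearity of $A$ creates, and how the answer depends on the force $S$.

For $n=1$, $S\equiv0$ and a uniformly convex flux, Oleinik's inequality gives $BV$ regularity. Degenerate one-dimensional fluxes are treated in \cite{BGJ,Jabin,Mar1}. In several dimensions the main tool is the kinetic formulation of Lions, Perthame and Tadmor \cite{LPT}. With $a=\partial_vA$, the function $f=\one_{v<u(t,x)}$ solves
\begin{equation}\label{eq:kin}
\partial_tf+a\cdot\nabla_xf=\partial_vm+S\,\delta_{v=u}
\end{equation}
for a measure $m\ge0$. Suppose that $S\equiv0$, that $a=a(v)$, and that $u$ takes values in a compact interval $I$ on which
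\begin{equation}\label{eq:LPT}
\sup_{\tau^2+|\xi|^2=1}|\{v\in I:|\tau+a(v)\cdot\xi|<\delta\}|\lesssim\delta^\alpha .
\end{equation}
Then velocity averaging gives $u\in W^{s,1}_{loc}$ for $s<\alpha/(2+\alpha)$ \cite{LPT}, and more under an additional assumption \cite{TT}. It was conjectured in \cite{LPT} that every $s<\alpha$ is reached. This would be optimal \cite{DW,Junca}, and it cannot follow from a bound on the mass of $m$ alone \cite{DW}. We refer to \cite{CHJ} for recent work related to the conjecture.

Less is known when a force is present. Gess and Lamy \cite{GL} used the sign of $m$, through its singular moments in $v$, to treat $S\in L^1$. For $n=1$ and $A(u)=|u|^{k+1}$ they reach every $s<\min(\frac13,\frac1{k+1})$. H\"older estimates for \emph{continuous} solutions with a bounded force are proved in \cite{ACCM}. For the multidimensional Burgers equation, where $\alpha=1/n$, our results read as follows.

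\begin{prop}\label{prop:burgers}
Let $n\ge2$ and $A(u)=\big(\frac{u^2}2,\frac{u^3}3,\dots,\frac{u^{n+1}}{n+1}\big)$.
\begin{enumerate}
\item[(i)] If $S$ is smooth, every bounded entropy solution of \eqref{eq:scl} belongs to $W^{s,n}_{loc}(\Omega)$ for all $s<1/n$.
\item[(ii)] For each $\sigma\in(0,1)$ there are a force $S=S(x_1)\in C^{0,\sigma}(\R)$ and a bounded entropy solution in $\R^{1+n}$ such that
\[
u\notin W^{s,1}_{loc}\qquad\forall s>\Big(n+\frac{1-\sigma}{1+\sigma}\Big)^{-1}.
\]
\end{enumerate}
\end{prop}

\begin{rem}
By $L^1$ contraction, a force in $C^{0,\sigma}$ propagates $W^{s,1}_{loc}$ regularity for every $s<\sigma$. One might therefore expect it to be harmless when $\sigma>1/n$. Part (ii) shows that this is wrong. The force in (ii) creates no oscillation in $x_n$. It holds a large number of small shocks in place, and these shocks keep the oscillations of the data from decaying.
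\end{rem}

For general fluxes we assume that there are an integer $k\ge1$ and $c_0>0$ such that
\begin{equation}\label{eq:ND}
\sum_{j=1}^k|\xi\cdot\partial_v^ja(t,v)|\ge c_0|\xi|\qquad\forall\,\xi\in\R^n,\ t\in\R,\ v\in I.
\end{equation}
For smooth $a=a(v)$, condition \eqref{eq:LPT} implies \eqref{eq:ND} with $k=\lfloor1/\alpha\rfloor$. Indeed, if \eqref{eq:ND} fails at $v_0$, some function $\xi\cdot(a(v)-a(v_0))$ is $O(|v-v_0|^{k+1})$, which forces $\alpha\le1/(k+1)$.

\begin{thm}\label{thm:smooth}
Let $A$ and $S$ be smooth and assume \eqref{eq:ND}. Every entropy solution $u:\Omega\to I$ of \eqref{eq:scl} satisfies
\[
u\in W^{s,k}_{loc}(\Omega)\qquad\forall s<\frac1k .
\]
The local bounds are uniform in $u$, and in $A,S$ ranging over bounded subsets of $C^\infty$ with $k$ and $c_0$ fixed.
\end{thm}

The special case $S\equiv0$, $A=A(u)$ is the conjecture of \cite{LPT} for smooth fluxes. The order $1/k$ cannot be improved in general \cite{DW,Junca}. Nor can the integrability $k$, since a shock does not lie in $W^{s,p}$ when $sp>1$. For forces of limited smoothness we obtain the following.

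\begin{thm}\label{thm:sobolev}
Let $A$ be smooth and satisfy \eqref{eq:ND}. Let $\sigma>0$ and $S=S(t,x)\in L^\infty\cap W^{\sigma,1}(\Omega)$. Every entropy solution $u:\Omega\to I$ of \eqref{eq:scl} satisfies
\[
u\in W^{s,1}_{loc}(\Omega)\qquad\forall s<\Big(k+\frac1{1+\sigma}\Big)^{-1}.
\]
\end{thm}

For the Burgers flux this exponent is sharp in the limits $\sigma\to0$ and $\sigma\to\infty$. For intermediate $\sigma$ a gap remains between Theorem~\ref{thm:sobolev} and Proposition~\ref{prop:burgers}(ii), which we have not closed. We also do not treat fluxes that depend on $x$.

To describe the proof of Theorem~\ref{thm:smooth}, follow a characteristic for a time $T$, together with all velocities within $H$ of it. They sweep out a thin tube, which contains a ball of radius about $TH^k$. We show, roughly, that outside a set of measure $T^{1-\e}H^{-\e}$ the solution stays within $H$ of the characteristic on such a tube. Treating the force as an error would restrict us to $T\le H$ and give only $s<1/(k+1)$. On longer times the force bends the tubes. Blow-up limits then solve equations whose flux is polynomial in time and may be linearly degenerate at every instant.

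We treat all these limit equations by induction on the number of space variables. The key quantity is the dissipation in Kruzhkov's inequality between $u$ and a translate of $u$. Its mass is bounded by the modulus of continuity of $u$, so it is negligible on most tubes. Where it vanishes, the translates of $u$ can be reordered into solutions of bounded variation in the direction of translation. For those, one variable can be dropped.

Several ingredients come from earlier work. The two-parameter scaling of the unforced equation and the use of De Giorgi's iteration are due to Silvestre \cite{Sil}. The $L^2$ contraction behind the reordering is due to Panov \cite{Panov} and Brenier \cite{Brenier}. Lemma~\ref{lem:epsreg} is a blow-up argument of the kind used in \cite{DOW,Sil}. Free transport is combined with monotonicity in $v$, as in Lemma~\ref{lem:m0}, in \cite{Mar2,ACCM}. The lifting to a model with more variables is inspired by Rothschild and Stein \cite{RS}, and the proof of Lemma~\ref{lem:avg} by H\"ormander \cite{Hor}. The corrugations in Proposition~\ref{prop:burgers}(ii) are scaled like the supercritical waves of \cite{Junca}.

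\begin{example}\label{ex:system}
Theorem~\ref{thm:smooth} does not extend to weakly coupled systems. Both fluxes in
\begin{equation}\label{eq:system}
\partial_tu+\partial_1\frac{u^2}2+\partial_2\frac{u^3}3=w,\qquad
\partial_tw+\partial_1\frac{w^3}3+\partial_2\frac{w^2}2=0
\end{equation}
satisfy \eqref{eq:ND} with $k=2$. Yet for each $s>4/9$ there is a bounded entropy solution in $(0,2)\times\R^2$ with $u\notin W^{s,1}_{loc}$.
\end{example}

\subsection*{Notation}
Points of space-time are written $p=(t,x)$. The symbol $\lesssim$ hides constants that do not depend on the scales under consideration. A dyadic number is one of $1,\frac12,\frac14,\dots$ Inequalities between functions hold almost everywhere. We write $f_u=\one_{v<u}$, and $m_u$ for the measure in \eqref{eq:kin}.

\subsection*{Structure of the paper}
All the results above are proved in Section~\ref{s:proofs}. Appendix~\ref{s:kinetic} lists the standard facts on entropy solutions that we use. Appendix~\ref{s:basic} proves a non-sharp averaging lemma and deduces the stability result, Lemma~\ref{lem:stab}, on which our compactness arguments rest.

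\section{Proofs of the main results}\label{s:proofs}

\subsection*{A model equation and its tubes}

Let $\cI$ be a finite set of pairs of integers $(i,j)$ with $i\ge0$ and $j\ge1$. We assume that, together with $(i,j)$, it contains all such pairs $(i',j')$ with $i'\le i$ and $j'\le j$. For $x=(x_{ij})\in\R^{\cI}$ consider the velocity field
\[
\ba(t,v)=(t^iv^j)_{(i,j)\in\cI}.
\]
Until the end of the proof of Theorem~\ref{thm:model}, a \emph{solution} is an entropy solution on an open set, with velocity field $\ba$, no force, and $|u|\le1$.

Given $p_0=(t_0,x_0)$, $v_0\in\R$ and $T,H>0$, define a linear map $L$ and a diffeomorphism $\Phi$ by
\begin{align*}
L\,\ba(t,v)&=T\,[\ba(t_0+Tt,v_0+Hv)-\ba(t_0+Tt,v_0)]\qquad\forall t,v,\\
\Phi(t,x)&=\Big(t_0+Tt,\ x_0+\int_{t_0}^{t_0+Tt}\ba(s,v_0)\,ds+Lx\Big).
\end{align*}
The component $(Lx)_{ij}$ involves only the $x_{i'j'}$ with $i'\le i$ and $j'\le j$, and the diagonal entries of $L$ are $T^{i+1}H^j$. The maps $(p,v)\mapsto(\Phi(p),v_0+Hv)$ form a group. They send $\partial_t+\ba\cdot\nabla_x$ to a multiple of itself, so $(u\circ\Phi-v_0)/H$ solves the same equation as $u$.

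Let $\QQ=(-1,1)\times(-1,1)^{\cI}$. We call $Q=Q(p_0,v_0;T,H)=\Phi(\QQ)$ the \emph{tube} with centre $p_0$, level $v_0$, duration $T$ and amplitude $H$, and we put $u^Q=(u\circ\Phi-v_0)/H$. We write $\lambda Q$ for the tube with the same data and duration $\lambda T$. Thus $\lambda\QQ=\{|t|<\lambda,\ |x_{ij}|<\lambda^{i+1}\}$. The \emph{core} of $Q$ is $\frac12Q$.

Let $Q$ and $Q'$ be tubes whose amplitudes and levels satisfy $H'\le\Lambda H$ and $|v'-v|\le\Lambda H$. There are $\lambda,c>0$, depending only on $\Lambda$ and $\cI$, such that:
\begin{enumerate}
\item[(T1)] if $T'\le\Lambda T$ and $Q'$ meets $Q$, then $Q'\subset\lambda Q$;
\item[(T2)] if $T'\le cT$ and the centre of $Q'$ lies in the closure of $\frac12Q$, then $\overline{Q'}\subset Q$.
\end{enumerate}
Indeed, by the group property we may take $Q=\QQ$, and then $Q'$ has diameter $O(T')$. We also use a covering property.
\begin{enumerate}
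\item[(T3)] Consider a family of tubes in a bounded set, with the same $T$ and $H$, in which intersecting members have levels within $2H$. It has a finite subfamily of bounded overlap whose cores cover the centres of all members.
\end{enumerate}
To see this, take a maximal subfamily for which the tubes $cQ$ are disjoint, with $c$ small. The covering follows from (T1), and the bounded overlap from (T1) and a comparison of volumes.

\begin{defn}
Let $u$ be a solution in $U$. A tube $Q(p,v;T,H)$ is \emph{flat} if it lies in $U$ and $|u-v|\le H$ on it. Let $E_u(T,H)$ be the set of $p\in U$ that are not the centre of any flat tube of duration $T$ and amplitude $H$. We call $u$ \emph{regular} if for every compact $K\subset U$ and all $\gamma\in(0,1)$, $\e>0$,
\[
|K\cap E_u(T,H)|\lesssim T^\gamma H^{-\e}\qquad\forall\,T>0,\ H\in(0,1].
\]
\end{defn}

Regularity is a local property. Two intersecting flat tubes of amplitude $H$ have levels within $2H$, so (T3) applies to flat tubes.

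\begin{thm}\label{thm:model}
For every $\cI$, every solution is regular.
\end{thm}

\subsection*{Covering by flat tubes}

\begin{lem}\label{lem:whitney}
Let $T\le T_0$ be dyadic, $H\le1$, and $K\subset U$ compact. Let $K'$ contain all flat tubes of amplitude $H$ and duration at most $T_0$ centred in $K$. Then $K\setminus E_u(T,H)$ is covered by the cores of finitely many flat tubes of amplitude $H$ and dyadic durations $T'\in[T,T_0]$. The sum of the measures of those of duration $T'$ is $\lesssim|K'\cap E_u(\lambda T',H)|$ if $T'<T_0$, and $\lesssim|K'|$ if $T'=T_0$. Here $\lambda$ and the constants depend only on $\cI$.
\end{lem}

\begin{proof}
For $p\in K\setminus E_u(T,H)$, take a flat tube $Q=Q(p,v;T',H)$ with $T'\le T_0$ dyadic and maximal. If $T'<T_0$, then $Q\subset E_u(\lambda T',H)$. Otherwise some $q\in Q$ is the centre of a flat tube $Q(q,v';\lambda T',H)$, and $|v-v'|\le2H$. By two applications of (T1) this tube contains $Q(p,v';2T',H)$, against maximality. Now apply (T3) for each $T'$.
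\end{proof}

Fix $\gamma\in(0,1)$ and $\e>0$. A \emph{cover} is a finite family of tubes $Q_l=Q(p_l,v_l;T_l,H_l)$, with $T_l,H_l$ dyadic and $\overline{2Q_l}\subset\QQ$, whose cores cover the closure of $\frac12\QQ$, and such that
\begin{equation}\label{eq:cover}
T_l\le\tfrac12H_l^\e,\qquad\sum_l|Q_l|\,T_l^{-\gamma}H_l^\e\le1 .
\end{equation}
It is \emph{adapted} to a function $u$ if for each $l$ either $(v_l,H_l)=(0,1)$, or $|u-v_l|\le\frac34H_l$ on $2Q_l$.

An \emph{$\eta$-solution} is an entropy solution in $\QQ$ with $|u|\le1$, whose force is bounded by $\eta$, and whose velocity field is within $\eta$ of $\ba$ for a fixed metric on $C^\infty([-3,3]^2)$.

\begin{lem}\label{lem:list}
Let $\mathcal E$ be a set of regular solutions in $\QQ$ that is closed in $L^1$. There are $\eta>0$ and a finite list of covers such that every $\eta$-solution within $L^1$ distance $\eta$ of $\mathcal E$ has an adapted cover in the list.
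\end{lem}

\begin{proof}
Let $u\in\mathcal E$, $\gamma'\in(\gamma,1)$, and let $K$ be the closure of $\frac12\QQ$. Take $h$ small and dyadic. Apply Lemma~\ref{lem:whitney} with amplitude $h$, with $T_0\in(\frac14h^\e,\frac12h^\e]$, and with $T$ to be chosen. By (T2) and (T3), the core of each resulting tube $Q$, of duration $T'$, is covered by the cores of boundedly many tubes $Q_l$ with the same level, duration $cT'$, amplitude $H_l=2h$, and $4Q_l\subset Q$. Then
\begin{equation}\label{eq:strict}
|u-v_l|\le\tfrac12H_l\quad\text{on }4Q_l.
\end{equation}
Since $u$ is regular, these tubes contribute to the sum in \eqref{eq:cover} at most a constant times
\[
T_0^{-\gamma}h^\e+\sum_{T'<T_0}T'^{\gamma'-\gamma}.
\]
We fix $h$ so that their contribution is below $\frac12$, whatever $T$ is.

It remains to cover $K\cap E_u(T,h)$. By (T2) there is a dyadic $c_h$ with $Q(p,0;c_hT,1)\subset Q(p,v;T,h)$ for all $|v|\le2$. If $p\in E_u(T,h)$, it follows that $Q(p,0;c_hT,1)\subset E_u(\lambda T,h)$. Indeed, a flat tube $Q(q,v;\lambda T,h)$ centred in this set would contain $Q(p,v;T,h)$, by (T1). So by (T3) we can cover $K\cap E_u(T,h)$ by cores of tubes with $(v_l,H_l)=(0,1)$, contributing at most $C_hT^{\gamma'-\gamma}$. For small $T$ we obtain a cover.

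By \eqref{eq:strict} and Lemma~\ref{lem:stab}, there is $\eta_u>0$ such that this cover is adapted to all $\eta_u$-solutions within distance $2\eta_u$ of $u$. By the same lemma $\mathcal E$ is compact, so finitely many balls of centre $u$ and radius $\eta_u$ cover it.
\end{proof}

The next lemma reduces regularity to counting the tubes on which $u$ is far from a given class of regular solutions.

\begin{lem}\label{lem:iter}
Let $\cD$ be a functional with values in $[0,\infty]$ on the solutions in $\QQ$. Assume that it is lower semicontinuous in $L^1$ and vanishes only at regular solutions. Then there is $\delta>0$ with the following property. Given a solution $u$ in $\QQ$, call a flat tube $Q$ \emph{exceptional} if $\cD(u^Q)>\delta$. Let $\beta_u(T,H)$ be the largest total measure of a disjoint family of exceptional tubes of duration $T$ and amplitude $H$. Then, uniformly in $u$,
\[
|\tfrac12\QQ\cap E_u(T,H)|\lesssim T^\gamma H^{-\e}\Big(1+\sum_{\substack{T',H'\text{ dyadic}\\H'\ge H}}\beta_u(T',H')\,T'^{-\gamma}H'^{\e}\Big).
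\]
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:list} to $\mathcal E=\{\cD=0\}$. By compactness and semicontinuity there is $\delta$ such that every solution with $\cD\le\delta$ has an adapted cover in the list. Let $c_1$ be the least amplitude occurring in the list.

Fix $T,H$ and write $E=E_u(T,H)$. Let $X(T')$ be the union of the cores of the exceptional tubes with dyadic duration in $[T,T']$ and dyadic amplitude at least $H$. We claim that every flat tube $Q$ with dyadic parameters $T'$ and $H'\ge c_1H$ satisfies
\begin{equation}\label{eq:claim}
|\tfrac12Q\cap E\setminus X(T')|\le C_*|Q|\,(T/T')^\gamma(H'/H)^\e .
\end{equation}
Choose $C_1\ge1$ by (T2) so that $\frac12Q\cap E=\emptyset$ whenever $c_1H\le H'<H$ and $T'>C_1T$. Choose $C_*=C_1^\gamma c_1^{-\e}$, so that \eqref{eq:claim} is trivial for $T'\le C_1T$. In the remaining case we argue by induction on $T'$. If $Q$ is exceptional, the left side vanishes. If not, the cover adapted to $u^Q$ gives flat tubes with parameters $(T_lT',H_lH')$ and measures at most $|Q||Q_l|$, whose cores cover $\frac12Q$. We apply \eqref{eq:claim} to these and sum, using \eqref{eq:cover}. This proves the claim.

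Taking $Q=\QQ$ bounds the part of $\frac12\QQ\cap E$ outside $X(1)$. A point of $X(T')\setminus X(T'/2)$ lies in the core of an exceptional tube with parameters $(T',H')$ for some $H'\ge H$. By (T2) it is the centre of a flat tube with parameters $(cT',H')$ inside that one, where $c\le\frac12$. By (T1), the union of the exceptional tubes with parameters $(T',H')$ has measure $\lesssim\beta_u(T',H')$. So (T3) and \eqref{eq:claim} give
\[
|E\cap X(T')\setminus X(T'/2)|\lesssim\sum_{H'\ge H}\beta_u(T',H')(T/T')^\gamma(H'/H)^\e .
\]
Summing over $T'$ concludes the proof.
\end{proof}

\subsection*{Removing one variable}

We prove Theorem~\ref{thm:model} by induction on $|\cI|$. If $\cI$ is empty, solutions are locally constant. Otherwise let $k$ be the largest $j$ occurring in $\cI$, and let $i_0$ be the largest $i$ with $(i,k)\in\cI$. We assume the theorem for $\cI\setminus\{(i_0,k)\}$. Denote the coordinate vectors by $e_{ij}$, and set
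\[
e=e_{i_0k},\qquad\Gamma(t)=\sum_{i=0}^{i_0}t^ie_{ik},\qquad u_\rho(t,x)=u(t,x+\rho e).
\]
The linear map of a tube centred at time $t_0$ satisfies
\begin{equation}\label{eq:Le}
Le=T^{i_0+1}H^ke,\qquad Le_{0k}=TH^k\,\Gamma(t_0).
\end{equation}

\begin{lem}\label{lem:weak}
Let $u$ be a solution in $\QQ$ such that
\begin{equation}\label{eq:weak}
|\{p\in\QQ\cap(\QQ-\rho e):|u_\rho-u|>h\}|\le M\rho h^{-k}\qquad\forall\rho,h\in(0,1].
\end{equation}
Then $|\frac12\QQ\cap E_u(T,H)|\lesssim(1+M)T^\gamma H^{-\e}$ for all $\gamma\in(0,1)$ and $\e>0$, with a constant independent of $u$ and $M$.
\end{lem}

\begin{proof}
Let $\cD(u)=\int_0^1\int_{\QQ\cap(\QQ-\rho e)}|u_\rho-u|\,dp\,d\rho$. If $\cD(u)=0$, then $u$ does not depend on $x_{i_0k}$ and solves the smaller model. Dropping this variable maps tubes onto tubes, so $u$ is regular and Lemma~\ref{lem:iter} applies. By \eqref{eq:Le}, an exceptional tube $Q$ satisfies
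\[
\fint_0^{r}|\{p\in Q\cap(Q-\rho e):|u_\rho-u|>cH\}|\,d\rho\ge c|Q|,\qquad r=T^{i_0+1}H^k,
\]
with $c=c(\delta)>0$. Summing over a disjoint family gives $\beta_u(T,H)\lesssim MT$.
\end{proof}

\begin{lem}\label{lem:m0}
A solution with $m_u=0$ is regular.
\end{lem}

\begin{proof}
It suffices to prove the analogue of \eqref{eq:weak} near each point, since Lemma~\ref{lem:weak} then applies on a short tube of level $0$ and amplitude $1$. We work at a fixed time $t$ near that point, in a small ball $B$, and fix $\tau>0$ much smaller than the radius of $B$.

Here $f=f_u$ solves the free transport equation, and $f(s)$ is nonincreasing in $v$ for every $s$. Hence, for $t-\tau\le s\le t$,
\[
\big(\partial_v+b(s,v)\cdot\nabla_x\big)f(t)\le0,\qquad b(s,v)=\int_s^t\partial_v\ba=\Big(jv^{j-1}\frac{t^{i+1}-s^{i+1}}{i+1}\Big)_{(i,j)\in\cI}.
\]
We take convex combinations of these inequalities and of $\partial_vf(t)\le0$, and integrate in $v$. For every smooth $\mu$ with values in $[0,1]$ this gives
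\begin{equation}\label{eq:mono}
f(t,x+\zeta,v+h)\le f(t,x,v),\qquad\zeta=\fint_{t-\tau}^t\int_v^{v+h}\mu(s,w)\,b(s,w)\,dw\,ds.
\end{equation}
Let $\psi(s,w)$ be the product of the Legendre polynomials of degree $i_0+1$ on $[t-\tau,t]$ and of degree $k-1$ on $[v,v+h]$, so that $|\psi|\le1$. It is orthogonal to every component of $b$ except the one of index $(i_0,k)$. Choose $\mu=\frac12(\lambda+\lambda'\psi)$ with $|\lambda'|\le\lambda\le1$. We find $c>0$ and $\zeta_0=\zeta_0(v)=O(\tau h)$ such that the inequality in \eqref{eq:mono} holds for all
\[
\zeta=\lambda\zeta_0+\rho e,\qquad0\le\lambda\le1,\quad|\rho|\le c\lambda h^k.
\]

Let $N\ge1$ be an integer, $|\rho|\le ch^k/N$, and
\[
P_v=\{x\in B:u(t,x)\le v,\ u(t,x+\rho e)>v+h\}.
\]
By \eqref{eq:mono} with $\zeta=\frac lN\zeta_0+\rho e$, $l\ge1$, the sets $P_v+\frac lN\zeta_0$, $0\le l<N$, are disjoint. By \eqref{eq:mono} with $\zeta=\frac{N-l}N\zeta_0+\rho e$ and with $\zeta=\frac lN\zeta_0$, they lie in
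\[
\{y\in2B:u(t,y-\zeta_0)>v,\ u(t,y)\le v+h\}.
\]
By \eqref{eq:mono} once more, this set has measure
\[
\int_{2B}[f(t,y-\zeta_0,v)-f(t,y,v+h)]\,dy\le Ch+|2B\cap\{v<u(t)\le v+h\}|.
\]
Integrating over $|v|\le1$ gives $\int_B(u_\rho-u-h)_+\,dx=\int|P_v|\,dv\lesssim h/N$. Both signs of $\rho$ are allowed, so \eqref{eq:weak} follows from Chebyshev's inequality.
\end{proof}

By Kruzhkov's inequality \eqref{eq:kato},
\[
\kappa_\rho:=-\partial_t|u_\rho-u|-\dv\int\ba\,|f_{u_\rho}-f_u|\,dv
\]
is a nonnegative measure on the common domain of $u$ and $u_\rho$. The following lemma is the central step.

\begin{lem}\label{lem:rigid}
A solution in $\QQ$ with $\kappa_\rho=0$ for almost every $\rho\in(0,1)$ is regular.
\end{lem}

\begin{proof}
\emph{Reordering the translates.} Fix $p_*=(t_*,x_*)\in\QQ$, a small ball $B$ about $x_*$, a small $r>0$, and a Lebesgue time $t_0<t_*$ very close to $t_*$. Put $F=\fint_0^rf_{u_\rho}\,d\rho$. For $y\in(0,1)$ let $W_y$ be the solution in $\{t>t_0\}$ with data
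\[
W_y(t_0,x)=\one_B(x)\sup\{v:F(t_0,x,v)>y\}.
\]
These solutions are ordered. Put $G=\int_0^1f_{W_y}\,dy$, so that $G=F$ in $B$ at time $t_0$. We have
\begin{align*}
(F-G)^2={}&\fint_0^r\!\int_0^1|f_{u_\rho}-f_{W_y}|\,dy\,d\rho-\frac12\fint_0^r\!\fint_0^r|f_{u_\rho}-f_{u_{\rho'}}|\,d\rho\,d\rho'\\
&-\frac12\int_0^1\!\int_0^1|f_{W_y}-f_{W_{y'}}|\,dy\,dy' .
\end{align*}
Apply $\partial_t+\ba\cdot\nabla_x$ and integrate in $v$. The first term gives a nonpositive measure, by \eqref{eq:kato}. The second gives zero by assumption. The third gives zero because the $W_y$ are ordered weak solutions. Integrating over a cone with base $B$, we find $F=G$ in a neighbourhood $U$ of $p_*$. Write $\nu_u=-\partial_vf_u=\delta_{v=u(p)}\,dp$. Then in $U\times\R$
\begin{equation}\label{eq:same}
\fint_0^r\nu_{u_\rho}\,d\rho=\int_0^1\nu_{W_y}\,dy=:\bar\nu,\qquad\fint_0^rm_{u_\rho}\,d\rho=\int_0^1m_{W_y}\,dy=:\bar m .
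\end{equation}

If $x$ and $x+\rho e$ lie in $B$, then
\[
\int_0^1|W_y(t_0,x+\rho e)-W_y(t_0,x)|\,dy=\int|F(t_0,x+\rho e,v)-F(t_0,x,v)|\,dv\lesssim\frac{|\rho|}r.
\]
So the total variation $M_y$ of $\partial_eW_y(t_0)$ is integrable in $y$. By $L^1$ contraction it bounds that of $\partial_eW_y(t)$ for $t>t_0$.

We now rescale a short tube of level $0$ and amplitude $1$, so that $p_*=0$ and $U\supset\Lambda\QQ$ for a large constant $\Lambda$. Chebyshev's inequality gives the analogue of \eqref{eq:weak} for $W_y$ in $\Lambda\QQ$, with $M\lesssim M_y$. With $E_y=\frac\Lambda2\QQ\cap E_{W_y}$, Lemma~\ref{lem:weak} yields
\begin{equation}\label{eq:Ey}
\int_0^1|E_y(T,H)|\,dy\lesssim T^{\gamma'}H^{-\e'}\qquad\text{for all }\gamma'\in(0,1),\ \e'>0.
\end{equation}

\emph{Splitting phase space.} By Lemma~\ref{lem:m0} we may apply Lemma~\ref{lem:iter} to each $u_\rho$ with $\cD(u)=m_u(\QQ\times\R)$. Fix dyadic $T,H$, and let $\lambda$ be large. Define two subsets of $\QQ\times\R$:
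\begin{itemize}
\item $(q,w)\in\mathcal B$ if no $W_y$ has a flat tube $Q(q,v;\lambda T,H)$ with $|v-w|\le H$;
\item $(q,w)\in\mathcal G$ if $|W_y-w|\le4H$ on $Q(q,w;T,H)$ for some $y$.
\end{itemize}
Let $Q=Q(p,v;T,H)\subset\QQ$ be exceptional for $u_\rho$, and put $\hat Q=Q\times[v-H,v+H]$. Then $\nu_{u_\rho}(\hat Q)=|Q|$ and, by scaling, $m_{u_\rho}(\hat Q)\gtrsim H^2|Q|/T$. If $\hat Q\not\subset\mathcal B$, some $W_y$ has a flat tube of duration $\lambda T$ centred in $Q$, with level within $2H$ of $v$. By (T1) this tube contains $Q(q,w;T,H)$ for every $(q,w)\in\hat Q$, so $\hat Q\subset\mathcal G$. Therefore
\begin{equation}\label{eq:beta}
\beta_{u_\rho}(T,H)\lesssim\nu_{u_\rho}(\mathcal B)+TH^{-2}\,m_{u_\rho}(\mathcal G).
\end{equation}
If $q$ is a Lebesgue point of $W_y$ and $(q,W_y(q))\in\mathcal B$, then $q\in E_y(\lambda T,H)$. So \eqref{eq:Ey} gives
\begin{equation}\label{eq:B}
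\bar\nu(\mathcal B)\lesssim T^{\gamma'}H^{-\e'}.
\end{equation}

\emph{The dissipation on $\mathcal G$.} Split the levels into intervals of length $H$ and apply (T3) in each. We get tubes $Q_l=Q(q_l,w_l;T,H)$ with $(q_l,w_l)\in\mathcal G$ such that the sets $R_l=\frac12Q_l\times[w_l-H,w_l+H]$ cover $\mathcal G$, and the sets $Q_l\times[w_l-4H,w_l+4H]$ have bounded overlap.

Fix $y$. Since the family is ordered and $(q_l,w_l)\in\mathcal G$, we have either $W_y\ge w_l-4H$ on $Q_l$ or $W_y\le w_l+4H$ on $Q_l$. In both cases the one-sided estimate \eqref{eq:energy}, rescaled to $Q_l$, gives
\begin{equation}\label{eq:onesided}
m_{W_y}(R_l)\lesssim\frac{H^2}T\,|Q_l\cap\{|W_y-w_l|\le4H\}|.
\end{equation}
Suppose that $Q_l$ contains a point $q'\in E_y(T,H)$. Then almost every point $q$ of the set on the right of \eqref{eq:onesided} lies in $E_y(\lambda T,H)$. Indeed, a flat tube $Q(q,v;\lambda T,H)$ would have $|v-w_l|\le5H$, and would contain $Q(q',v;T,H)$ by (T1). So these indices $l$ contribute at most $CH^2T^{-1}|E_y(\lambda T,H)|$ in total.

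The other $Q_l$ lie in $K\setminus E_y(T,H)$ for a fixed compact set $K$, which we cover by Lemma~\ref{lem:whitney} with $T_0=1$. On a flat tube $Q$ with parameters $(T',H)$, estimate \eqref{eq:energy} gives $m_{W_y}(\frac12Q\times\R)\lesssim H^2|Q|/T'$. Altogether
\[
m_{W_y}(\mathcal G)\lesssim H^2\Big(1+\sum_{T\le T'\le1}\frac{|E_y(\lambda T',H)|}{T'}\Big),
\]
and \eqref{eq:Ey} gives $\bar m(\mathcal G)\lesssim H^2T^{\gamma'-1}H^{-\e'}$.

\emph{Conclusion.} By this bound, \eqref{eq:same} and \eqref{eq:B}, the average over $\rho$ of the right side of \eqref{eq:beta} is $\lesssim T^{\gamma'}H^{-\e'}$. Take $\gamma'>\gamma$ and $\e'<\e$. Then the series in Lemma~\ref{lem:iter}, extended to all dyadic $T',H'$, converges for almost every $\rho$. Choosing such a $\rho$ small, we get $|\frac14\QQ\cap E_u(T,H)|\lesssim T^\gamma H^{-\e}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
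The functional $\cD(u)=\int_0^1\kappa_\rho(\QQ\cap(\QQ-\rho e))\,d\rho$ is lower semicontinuous by Fatou's lemma. By Lemma~\ref{lem:rigid} it may be used in Lemma~\ref{lem:iter}. Let $u$ be any solution. Suppose that for some $s\in[0,1/k)$ we know that
\begin{equation}\label{eq:Ps}
\int_K|u_\rho-u|\lesssim\rho^s\qquad\text{for all compact $K$ and small }\rho>0.
\end{equation}
This is true for $s=0$. Testing the definition of $\kappa_\rho$ with a cut-off gives $\kappa_\rho(K)\lesssim\rho^s$. By \eqref{eq:Le}, an exceptional tube satisfies $\fint_0^r\kappa_\rho(Q)\,d\rho\gtrsim H|Q|/T$, where $r=T^{i_0+1}H^k\le TH^k$. Hence, locally,
\[
\beta_u(T,H)\lesssim\min\big(1,T^{1+s}H^{ks-1}\big)\le TH^{-\theta},\qquad\theta=\frac{1-ks}{1+s},
\]
and Lemma~\ref{lem:iter} gives
\begin{equation}\label{eq:theta}
|K\cap E_u(T,H)|\lesssim T^\gamma H^{-\theta-\e}\qquad\text{for all }\gamma\in(0,1),\ \e>0.
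\end{equation}

We use this to improve \eqref{eq:Ps}. By \eqref{eq:Le}, if $(t,x)\notin E_u(2\rho H^{-k},H)$ and $|\rho'|\le\rho$, then $|u(t,x+\rho'\Gamma(t))-u(t,x)|\le2H$ whenever both points are Lebesgue points. We integrate \eqref{eq:theta} in $H$, using also the trivial bound $|K|$. For a small interval $J$ and a small ball $B$ we obtain
\[
\int_J\sup_{|\rho'|\le\rho}\|u(t,\cdot+\rho'\Gamma(t))-u(t)\|_{L^1(3B)}\,dt\lesssim\rho^{s'}\qquad\forall s'<\frac1{k+\theta}=\frac{1+s}{1+k}.
\]
Fix $i_0+1$ disjoint closed intervals in the first half of $J$. Given $\rho$, choose in each a Lebesgue time $t_l$ at which the supremum, taken over $|\rho'|\le C\rho$, is $\lesssim\rho^{s'}$. If $J$ is short enough, local $L^1$ contraction gives
\[
\|u(t,\cdot+\rho'\Gamma(t_l))-u(t)\|_{L^1(2B)}\lesssim\rho^{s'}
\]
for almost every $t$ in the second half of $J$. By the Vandermonde formula, $e=\sum_lc_l\Gamma(t_l)$ with $|c_l|\le C$. The triangle inequality now gives \eqref{eq:Ps} with $s'$ in place of $s$.

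The iterates of $s\mapsto(1+s)/(1+k)$ converge to $1/k$. So \eqref{eq:theta} holds with $\theta$ arbitrarily small.
\end{proof}

\subsection*{Lifting the forced equation to the model}

We return to the setting of Theorem~\ref{thm:smooth}, with $I=[-1,1]$. Fix a compact set $K$ and an open set $\Omega'$ with $K\subset\Omega'\Subset\Omega$. After a cut-off we may assume that $A$, $S$ and all their derivatives are bounded, and that \eqref{eq:ND} holds for $(t,x,v)$ near $\overline{\Omega'}\times I$. Fix $\gamma\in(0,1)$ and set
\[
\e=k(1-\gamma),\qquad M=\lceil k/\e\rceil,\qquad\cI=\{0,\dots,M\}\times\{1,\dots,k\}.
\]
For a smooth function $g(t,v)$, let $\Pi g$ be the sum of its Taylor monomials at the origin with exponents in $\cI$.

A \emph{characteristic} is a solution of $\dot X=a(t,V)$, $\dot V=S(t,X,V)$. Let $V$ be the second component of a characteristic, and let $X$ be any primitive of $a(t,V(t))$. The derivatives of $X$ and $V$ of each order are uniformly bounded. Given $t_0,T,H$, put
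\[
\tilde a(t,v)=T\,[a(s,V(s)+Hv)-a(s,V(s))],\qquad s=t_0+Tt.
\]
Define a linear map $L:\R^{\cI}\to\R^n$ by $L\ba=\Pi\tilde a$, and set
\[
\Psi(t,x)=(s,X(s)+Lx).
\]
We call $\Psi$ a \emph{$\delta$-chart} if $H\le\delta$, $T\le\delta^2H^\e$, $\Psi(\QQ)\subset\Omega'$, and
\begin{equation}\label{eq:chart}
|u-V|\le H,\qquad|S(\cdot,\cdot,u)-\dot V|\le\delta H/T\qquad\text{on }\Psi(\QQ).
\end{equation}

Let $\delta$ be small. We have $\|L\|\lesssim TH$ and $Le_{0j}=TH^j\partial_v^ja(t_0,V(t_0))/j!$. By \eqref{eq:ND}, $L$ has a right inverse $R$ with
\begin{equation}\label{eq:R}
\|R\|\lesssim(TH^k)^{-1}.
\end{equation}
Since $T^M\le H^k$, Taylor's formula shows that $\tilde a-\Pi\tilde a=O(TH^{k+1})$ in every $C^N([-3,3]^2)$. So $\ba_\Psi=\ba+R(\tilde a-\Pi\tilde a)$ satisfies
\[
L\ba_\Psi=\tilde a,\qquad\|\ba_\Psi-\ba\|_{C^N}\le C_NH .
\]
Now pull back \eqref{eq:kin} by the submersion $(t,x,v)\mapsto(\Psi(t,x),V(s)+Hv)$. We find that
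\[
u^\Psi=(u\circ\Psi-V(s))/H
\]
is an entropy solution in $\QQ$ with velocity field $\ba_\Psi$. By \eqref{eq:chart} it is bounded by $1$ and its force is bounded by $\delta$.

\begin{lem}\label{lem:children}
There are $\delta,c_1>0$ with the following property. For every $\delta$-chart $\Psi$, with parameters $(T,H)$, there are a cover $(Q_l)$ with $T_lH_l^k\ge c_1$, and $\delta$-charts $\Psi_l$ with parameters $(TT_l,HH_l)$, such that for every Borel function $g\ge0$
\begin{equation}\label{eq:children}
\int_{\frac12\QQ}g\circ\Psi\le\sum_l|Q_l|\int_{\frac12\QQ}g\circ\Psi_l .
\end{equation}
\end{lem}

\begin{proof}
By Theorem~\ref{thm:model}, Lemma~\ref{lem:list} applies to the set $\mathcal E$ of all solutions of the model in $\QQ$. By Lemma~\ref{lem:stab}, the distance from $u^\Psi$ to $\mathcal E$ tends to zero with $\delta$, uniformly in $\Psi$. So for small $\delta$ some cover $(Q_l)$ from a fixed finite list is adapted to $u^\Psi$. Write $p_l=(t_l,x_l)$ and $Q_l=\Phi_l(\QQ)$.

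We define $\Psi_l$ with central time $t_0+Tt_l$, parameters $(TT_l,HH_l)$, and the following curves $X_l,V_l$. If $(v_l,H_l)=(0,1)$, take $V_l=V$ and $X_l=X+Lx_l$. Otherwise take the characteristic through $\Psi(p_l)$ with $V_l=V+Hv_l$ at that time. Put
\[
w(t)=H^{-1}(V_l-V)(t_0+Tt)-v_l .
\]
In the first case $w=0$. In the second case, \eqref{eq:chart} gives, on $(t_0-T,t_0+T)$,
\[
|\dot V_l-\dot V|\le\delta H/T+C(H+|X_l-X|+|V_l-V|),\qquad|\dot X_l-\dot X|\le C|V_l-V|.
\]
By Gronwall's lemma $|X_l-X|+|V_l-V|\lesssim H$, and then $|w|+|\dot w|\lesssim\delta$ on $(-1,1)$. Also $|w^{(N)}|\le C_NT^N/H\le C_NT$ for $N>M$. By interpolation, $w\to0$ in $C^\infty([-1,1])$ as $\delta\to0$, uniformly in $\Psi$.

Write $\tau=t_l+T_lt$, and define $\tilde L_l$ and $\tilde\Phi_l$ by
\begin{align*}
\tilde L_l\ba&=\Pi\big(T_l[\ba_\Psi(\tau,v_l+w(\tau)+H_lv)-\ba_\Psi(\tau,v_l+w(\tau))]\big),\\
\tilde\Phi_l(t,x)&=\Big(\tau,\ x_l+\int_{t_l}^\tau\ba_\Psi(\tau',v_l+w(\tau'))\,d\tau'+\tilde L_lx\Big).
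\end{align*}
Since $L\ba_\Psi=\tilde a$, we have exactly $\Psi_l=\Psi\circ\tilde\Phi_l$. As $\delta\to0$, $\tilde\Phi_l\to\Phi_l$ in $C^1(\overline\QQ)$, uniformly in $\Psi$. So for small $\delta$ the sets $\tilde\Phi_l(\frac12\QQ)$ cover $\frac12\QQ$, we have $\tilde\Phi_l(\QQ)\subset2Q_l$, and the Jacobian of $\tilde\Phi_l$ is at most $2|Q_l|/|\QQ|\le|Q_l|$. This gives \eqref{eq:children}.

It remains to see that $\Psi_l$ is a $\delta$-chart. The conditions on its parameters follow from \eqref{eq:cover}, and $\Psi_l(\QQ)\subset\Psi(\QQ)$. In the first case \eqref{eq:chart} is inherited from $\Psi$. In the second case, on $\Psi_l(\QQ)$ we have $|u-V_l|\le H(\frac34H_l+|w|)\le HH_l$. Therefore $|S(\cdot,\cdot,u)-\dot V_l|\le CHH_l$ there, which suffices because $TT_l\le\delta^2$.
\end{proof}

We fix this $\delta$. The next lemma provides the first charts.

\begin{lem}\label{lem:epsreg}
There is $\eta>0$ such that, if $p\in K$, $\rho\le\eta^2$ and
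\begin{equation}\label{eq:small}
m_u(B(p,\rho/\eta)\times\R)\le\eta\rho^n,
\end{equation}
then $u$ oscillates by at most $\delta/2$ in $B(p,\rho)$.
\end{lem}

\begin{proof}
Otherwise take counterexamples with $\eta\to0$, and rescale $B(p,\rho)$ to the unit ball. By Lemma~\ref{lem:stab} a subsequence converges to a solution in $\R^{1+n}$ with no force, no dissipation, and a velocity field $a(v)$ satisfying \eqref{eq:ND}. Its kinetic function $f(\cdot,v)$ is invariant along $(1,a(v))$. By \eqref{eq:ND}, any interval $(v,v')\subset I$ contains levels $v_0<\dots<v_n$ for which the vectors $(1,a(v_l))$ form a basis. Moving along these vectors in turn and using monotonicity in $v$, we get $f(\cdot+z,v')\le f(\cdot,v)$ for all $z\in\R^{1+n}$. So the limit is constant. By Lemma~\ref{lem:stab} the convergence is uniform on the unit ball, a contradiction.
\end{proof}

\subsection*{Proofs of Theorem~\ref{thm:smooth} and Theorem~\ref{thm:sobolev}}

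\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Let $z\in\R^{1+n}$ be small and $g=|u(\cdot+z)-u|^k$. By \eqref{eq:R} there is $C_0$ such that $\Psi(\frac12\QQ)+z\subset\Psi(\QQ)$ whenever $TH^k\ge C_0|z|$. In that case $g\lesssim H^k$ on $\Psi(\frac12\QQ)$. We claim that all $\delta$-charts with $TH^k\ge C_0|z|$ satisfy
\begin{equation}\label{eq:final}
\int_{\frac12\QQ}g\circ\Psi\le C_*|z|^\gamma T^{-\gamma}H^\e=C_*H^k\Big(\frac{|z|}{TH^k}\Big)^\gamma .
\end{equation}
For large $C_*$ this holds when $c_1TH^k<C_0|z|$. Otherwise the charts $\Psi_l$ of Lemma~\ref{lem:children} are again of the kind considered, and have duration at most $T/2$. If they satisfy \eqref{eq:final}, so does $\Psi$, by \eqref{eq:children} and \eqref{eq:cover}. The claim follows by induction.

Let $\rho_0$ be a small dyadic number, and suppose that \eqref{eq:small} holds for some $p\in K$ and $C|z|\le\rho\le\rho_0$. Take a characteristic through $p$ whose initial level is an essential value of $u$ in $B(p,\rho)$. With $H=\delta$ and $T=c\rho$ it defines a $\delta$-chart, by Lemma~\ref{lem:epsreg}. Since $H$ is now fixed, $L/T$ is bounded and has a bounded right inverse. So the image under $\Psi$ of Lebesgue measure on $\frac12\QQ$ has density $\gtrsim\rho^{-1-n}$ on a ball $B(p,c'\rho)$. By \eqref{eq:final},
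\begin{equation}\label{eq:ball}
\int_{B(p,c'\rho)}g\lesssim\rho^{1+n}(|z|/\rho)^\gamma .
\end{equation}

By \eqref{eq:energy}, $m_u$ has bounded mass over $\Omega'$. Hence any set of points of $K$ at which \eqref{eq:small} fails at scale $2\rho$ is covered by $O(\rho^{-n})$ balls of radius $c'\rho$ centred in that set. Sort the points of $K$ by the largest dyadic $\rho\in[C|z|,\rho_0]$ for which \eqref{eq:small} holds. Those with no such $\rho$ have measure $\lesssim|z|$. By \eqref{eq:ball},
\[
\int_K|u(\cdot+z)-u|^k\lesssim|z|+\sum_\rho\rho^{1-\gamma}|z|^\gamma\lesssim|z|^\gamma .
\]
As $\gamma<1$ is arbitrary, the theorem follows. All constants, including those obtained by compactness, depend on $A$ and $S$ only through $k$, $c_0$ and bounds on their derivatives.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sobolev}]
Let $s_0<1/k$. Cover a compact set $K\subset\Omega$ by a grid of cubes $D$ of small side $\ell\ge|z|$, and let $\Lambda$ be large compared with the speed of propagation. Let $P_D$ be the $L^2(\Lambda D)$ projection of $S$ on polynomials of degree at most $\sigma$. By standard polynomial approximation,
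\[
\|P_D\|_{L^\infty(\Lambda D)}\lesssim1,\qquad\sum_D\|S-P_D\|_{L^1(\Lambda D)}\lesssim\ell^\sigma .
\]
Let $w_D$ be the entropy solution with force $P_D\one_{\Lambda D}$ and data $u\one_{\Lambda D}$ at a Lebesgue time just before $3D$. Local $L^1$ contraction gives $\sum_D\|u-w_D\|_{L^1(3D)}\lesssim\ell^{1+\sigma}$.

In $3D$ the values of $w_D$ lie within $C\ell$ of $I$, where \eqref{eq:ND} still holds. After rescaling $D$ to unit size, the fluxes and forces stay bounded in $C^\infty$. Theorem~\ref{thm:smooth} therefore gives $\|w_D(\cdot+z)-w_D\|_{L^1(D)}\lesssim|D|(|z|/\ell)^{s_0}$. Hence
\[
\|u(\cdot+z)-u\|_{L^1(K)}\lesssim\ell^{1+\sigma}+(|z|/\ell)^{s_0}.
\]
Choosing $\ell^{1+\sigma+s_0}=|z|^{s_0}$ bounds this by $|z|^s$, where $\frac1s=\frac1{s_0}+\frac1{1+\sigma}$.
\end{proof}

\subsection*{Corrugated shocks}

\begin{proof}[Proof of Proposition~\ref{prop:burgers}]
Part (i) is Theorem~\ref{thm:smooth} with $k=n$. For (ii), fix $\varphi\in C_c^\infty(-2,2)$ with $\varphi=1$ on $[-1,1]$. Let $\ell>0$, $h=\ell^{(1+\sigma)/2}$ and $b\in\R$. Writing $x_0=t$, put
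\[
y=\frac{x_1-b}\ell,\qquad\vartheta=\frac{(n-1)h^2x_{n-2}-(n+1)x_n}{\ell h^{n-1}},\qquad Y=y-\tfrac12\sin\vartheta,
\]
and define
\begin{equation}\label{eq:cell}
u=-h\,\varphi(y)\sgn Y,\qquad S=\ell^\sigma\varphi(y)\varphi'(y).
\end{equation}
Since $h^2/\ell=\ell^\sigma$, both $h\varphi(y)$ and $-h\varphi(y)$ are smooth solutions with force $S$. The surface $Y=0$ lies where $\varphi=1$, and across it $u$ jumps from $h$ to $-h$ as $Y$ increases. The normal flux at the state $hv$ is
\[
\nabla_{t,x}Y\cdot(hv,A(hv))=\frac{h^2}{2\ell}\Big[1-(1-v^2)(1+v^{n-1}\cos\vartheta)\Big].
\]
This is not constant in $v$, so $\nabla Y\ne0$. It takes the same value at $v=\pm1$ and no larger value in between. These are the Rankine--Hugoniot and Oleinik conditions for a decreasing jump. So \eqref{eq:cell} is an entropy solution, supported in the slab $|x_1-b|<2\ell$.

Choose disjoint intervals $I_j\subset(0,2)$ of length $j^{-2}$, for large $j$. Put $\ell_j=2^{-j}$ and $h_j=\ell_j^{(1+\sigma)/2}$. Fill the middle third of $I_j$ with as many disjoint slabs \eqref{eq:cell} of parameter $\ell_j$ as possible. The sum over all slabs is a bounded entropy solution $u$, and its force $S(x_1)$ belongs to $C^{0,\sigma}$.

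In the slabs of $I_j$, translating $x_n$ by $r_j=\pi\ell_jh_j^{n-1}/(n+1)$ changes the sign of $\sin\vartheta$. It thus changes $u$ by $2h_j$ on the set $|y|<\frac12|\sin\vartheta|$. On the cube $K=[0,2]^{1+n}$ this gives
\begin{equation}\label{eq:lower}
\int_{K\cap\{x_1\in I_j\}}|u(\cdot+r_je_n)-u|\gtrsim j^{-2}h_j,\qquad r_j=\frac\pi{n+1}\,h_j^{\,n+\frac{1-\sigma}{1+\sigma}} .
\end{equation}
If $u\in W^{s,1}_{loc}$, the left side is $O(r_j^s)$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Example~\ref{ex:system}]
Let $u,S$ be as above, with $n=2$ and $\sigma>3/5$. Let $w$ solve the second equation of \eqref{eq:system} with data $S(x_1)$. In a slab of $I_j$ we have $|\partial_1(S^2)|\lesssim\ell_j^{2\sigma-1}$, which is small. So for $t\le2$ the solution $w$ stays classical and supported in each slab, and $|w-S|\lesssim\ell_j^{3\sigma-1}$ there.

Let $\tilde u_j$ solve the first equation with force $w\one_{I_j}$ and data $u(0)\one_{I_j}$. Then $|\tilde u_j|\lesssim\ell_j^\sigma$, which also bounds its speed of propagation in $x_1$. So $\tilde u_j$ stays supported in $\{x_1\in I_j\}$, and $(\sum_j\tilde u_j,w)$ solves \eqref{eq:system}. By $L^1$ contraction, the local $L^1$ distance between $\tilde u_j$ and $u\one_{I_j}$ is $\lesssim j^{-2}\ell_j^{3\sigma-1}$. This is $o(j^{-2}h_j)$ because $\sigma>3/5$. So \eqref{eq:lower}, with time restricted to $[\frac12,\frac32]$, holds for $\sum_j\tilde u_j$. Finally $(2+\frac{1-\sigma}{1+\sigma})^{-1}\to\frac49$ as $\sigma\to\frac35$.
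\end{proof}

\appendix

\section{Entropy solutions with a bounded force}\label{s:kinetic}

We recall some classical facts from \cite{Kru,LPT,Per}; see also \cite[Appendix A]{GL}. Let $a(t,v)$ be smooth, and regard the force as a bounded function of $(t,x)$. A bounded function $u$ is an entropy solution if and only if $f=f_u$ solves \eqref{eq:kin} with a nonnegative Radon measure $m$ that vanishes for large $|v|$. Bounded initial data determine a unique entropy solution. It obeys the maximum principle, and ordered data give ordered solutions.

Integrating \eqref{eq:kin} in $v$ from either side gives
\begin{align*}
m(\cdot,v)&=-\partial_t(u-v)_+-\dv\int_v^\infty af\,dw+S\one_{u>v}\\
&=-\partial_t(v-u)_+-\dv\int_{-\infty}^va(1-f)\,dw-S\one_{u<v}.
\end{align*}
Let $\chi\ge0$ be a test function and $|S|\le1$. The first formula gives
\begin{equation}\label{eq:energy}
\operatorname*{ess\,sup}_t\int\chi\,(u-v)_+\,dx+\int\chi\,dm(\cdot,v)\le C\|\chi\|_{C^1}\,|\{u>v\}\cap\supp\chi|.
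\end{equation}
For bounded $v$, the constant depends only on $a$ and on an \emph{upper} bound for $u$ on $\supp\chi$. The second formula gives the same estimate with $(v-u)_+$ and $\{u<v\}$, and then only a \emph{lower} bound for $u$ enters. We refer to both versions as \eqref{eq:energy}.

Two entropy solutions $u,w$ with the same velocity field and forces $S_u,S_w$ satisfy Kruzhkov's inequality
\begin{equation}\label{eq:kato}
\partial_t|u-w|+\dv\int a\,|f_u-f_w|\,dv\le|S_u-S_w| .
\end{equation}
Integrating it over cones gives local $L^1$ contraction between Lebesgue times, that is, Lebesgue points of $t\mapsto(u(t),w(t))\in L^1_{loc}$.

\section{Compactness and uniform bounds}\label{s:basic}

The field $\ba$ need not satisfy \eqref{eq:LPT} at any fixed time. We therefore need an averaging lemma under a condition of H\"ormander type. Its exponent plays no role.

\begin{lem}\label{lem:avg}
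Let $a$ be smooth in a neighbourhood of a compact rectangle $\mathcal R\subset\R_t\times\R_v$. Assume that in this neighbourhood
\begin{equation}\label{eq:hor}
\sum_{j\ge1,\ 2i+j+2\le N}|\xi\cdot\partial_t^i\partial_v^ja|\ge c|\xi|\qquad\forall\xi\in\R^n .
\end{equation}
Let $g\in L^1(\R^{n+2})$ vanish for $(t,v)\notin\mathcal R$ and solve $\partial_tg+a\cdot\nabla_xg=\mu_0+\partial_v\mu_1$. Assume that $\mu_0$, $\mu_1$ and $\partial_vg$ are measures of mass at most $\Lambda$. Then
\[
\|g(\cdot,\cdot+z,\cdot)-g\|_{L^1}\le C\Lambda|z|^{1/N}\qquad\forall z\in\R^n,
\]
where $C$ depends only on $n,N,c$, the rectangle, its neighbourhood, and $\|a\|_{C^{N+2}}$.
\end{lem}

\begin{proof}
Mollifying in $x$, we may assume $\nabla_xg\in L^1$. For small $h$ let $B_h(t,v)$ be the convex hull of the vectors $\pm h^{2i+j+2}\partial_t^i\partial_v^ja(t,v)$, with $(i,j)$ as in \eqref{eq:hor}. It contains a ball of radius $\gtrsim h^N$, and $\lambda^NB_h\subset B_{\lambda h}$ for $\lambda\le1$. For $|s|\le h^2$ and $|w|\le h$, Taylor's formula gives
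\begin{equation}\label{eq:Bh}
B_h(t,v)\subset CB_h(t+s,v+w),\qquad h^3\partial_va(t+s,v+w)\in CB_h(t,v).
\end{equation}
Let $d_{t,v}(z)=\|g(t,\cdot+z,v)-g(t,\cdot,v)\|_{L^1(\R^n)}$, which is even and subadditive in $z$. Let $\phi_s$ be the flow of $\partial_t+a\cdot\nabla_x$. Set
\[
\omega_h(t,v)=\sup_{B_h(t,v)}d_{t,v},\qquad D(h)=\int\omega_h\,dt\,dv,\qquad\Theta(h)=\fint_0^{h^2}\|g\circ\phi_s-g\|_{L^1}\,ds.
\]

\emph{First,} $D(h)\le C(\Theta(h)+h\Lambda)$. Shift $v$ by $w$, apply $\phi_s$, shift $v$ back, and apply $\phi_{-s}$. The result is the translation of $x$ by
\[
\zeta(s,w)=\int_t^{t+s}[a(r,v+w)-a(r,v)]\,dr.
\]
All four maps preserve measure, so
\[
\int d_{t,v}(\zeta(s,w))\,dt\,dv\le2\|g\circ\phi_s-g\|_{L^1}+2|w|\Lambda.
\]
It remains to bound $\omega_h(t,v)$ by the mean of $d_{t,v}\circ\zeta$ over $[0,h^2]\times[0,h]$.

By John's lemma, choose linear coordinates in which $B_h(t,v)$ is comparable to the unit ball. Then $\tilde\zeta(s,w)=\zeta(h^2s,hw)$ is within $O(h)$ in $C^2$ of a polynomial that vanishes for $w=0$, and whose coefficients are bounded and span $\R^n$ uniformly. Such polynomials form a compact set. So there are $n$ points $(s_l,w_l)$, uniformly inside the unit square, with $|\det(\partial_w\tilde\zeta(s_l,w_l))_l|\gtrsim1$. For $s_l'$ near $s_l$, the map $(w'_l)_l\mapsto\sum_l\tilde\zeta(s_l',w_l')$ is then a diffeomorphism of bounded distortion near $(w_l)_l$. Its image contains a fixed ball $B'$ of radius $\gtrsim1$. By subadditivity, $\fint_{B'}d_{t,v}\lesssim\fint d_{t,v}\circ\tilde\zeta$. Averaging $d(z)\le d(y+z)+d(y)$ over $y\in\frac12B'$ bounds $d_{t,v}$ on a ball about the origin, and hence on $B_h(t,v)$.

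\emph{Second,} $\Theta(h)\le CD(\lambda h)+C_\lambda h\Lambda$, with $C$ independent of $\lambda\in(0,1)$. Fix $(t,v)$. Let $\varrho$ be a smooth probability density supported in $\lambda^NB_h(t,v)$, with $\|z\cdot\nabla\varrho\|_{L^1}\le C$ for all $z$ in that set. Let $\psi$ be a mollifier at scale $\ell=\lambda^Nh$, and put
\[
G(r)=\int\psi(w)\,\varrho*g(r,\cdot,v+w)\,dw.
\]
For $t\le r\le t+h^2$, \eqref{eq:Bh} gives
\[
\|G(r)-g(r,\cdot,v)\|_{L^1}\le C\omega_{\lambda h}(r,v)+\int\psi(w)\|g(r,\cdot,v+w)-g(r,\cdot,v)\|_{L^1}\,dw.
\]
Moreover,
\begin{align*}
(\partial_r+a(r,v)\cdot\nabla_x)G={}&\int\psi(w)\,[a(r,v)-a(r,v+w)]\cdot\nabla\varrho*g(r,\cdot,v+w)\,dw\\
&+\varrho*\int\big(\psi(w)\mu_0-\psi'(w)\mu_1\big)(r,\cdot,v+w)\,dw .
\end{align*}
By \eqref{eq:Bh} the bracket lies in $Ch^{-2}\lambda^NB_h(t,v)$. Since $\nabla\varrho$ has mean zero, the first term has $L^1_x$ norm at most $Ch^{-2}\int\psi(w)\,\omega_{\lambda h}(r,v+w)\,dw$. Integrating along the flow, and then in $(t,v)$, gives $\Theta(h)\le CD(\lambda h)+C(\ell+h^2/\ell)\Lambda$.

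Together, $D(h)\le C_0D(\lambda h)+C_\lambda h\Lambda$. Since $\nabla_xg\in L^1$, the ratio $D(h)/h$ is bounded. Taking $\lambda=1/(2C_0)$ gives $D(h)\lesssim h\Lambda$. This proves the lemma for small $z$. For the other $z$, use $\|g\|_{L^1}\lesssim\Lambda$.
\end{proof}

The second part of the next lemma adapts the De Giorgi argument of \cite{Sil}.

\begin{lem}\label{lem:stab}
Let $J$ be a compact interval and $U\subset J\times\R^n$ be open. Let $a_l\to a$ in $C^\infty$ near $J\times[-1,1]$, where $a$ satisfies \eqref{eq:hor} for some $N$. Let $u_l$ be entropy solutions in $U$ with $|u_l|\le1$, velocity fields $a_l$, and forces tending to $0$ in $L^\infty$. Then a subsequence converges in $L^1_{loc}$ to an unforced entropy solution $u$ with velocity field $a$. If $u\le b$ on an open set $U'\subset U$, then along this subsequence
\[
\limsup_l\ \operatorname*{ess\,sup}_Ku_l\le b\qquad\text{for every compact }K\subset U'.
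\]
The corresponding statement holds for lower bounds.
\end{lem}

Both $\ba$ and any field satisfying \eqref{eq:ND} satisfy \eqref{eq:hor}.

\begin{proof}
We apply Lemma~\ref{lem:avg} to $g=\chi(t,x)\psi(v)f_{u_l}$, where $\chi$ is a cut-off and $\psi$ increases from $0$ to $1$. Then
\[
\mu_1=\chi\psi m,\qquad\mu_0=-\chi\psi'm+\chi\psi S\delta_{v=u_l}+\psi f_{u_l}(\partial_t+a_l\cdot\nabla_x)\chi,
\]
and their masses are controlled by \eqref{eq:energy}. If $\psi$ rises just below $v=-1$, we get a uniform $L^1$ modulus of continuity for $\chi u_l$ in $x$. Since $\partial_tu_l$ is bounded in $W^{-1,\infty}$, compactness follows. The entropy inequalities pass to the limit.

Now fix a ball $B\Subset U'$ and $\eta>0$. Let $B_j=\frac12(1+2^{-j})B$, $b_j=b+\eta(2-2^{-j})$, and
\[
Y_j=|B_j\cap\{u_l>b_j\}|.
\]
Take $\chi$ supported in $B_j$ and equal to $1$ on $B_{j+1}$. Let $\psi$ rise between $b_j$ and $\frac12(b_j+b_{j+1})$, and put $\bar g=\int g\,dv$. By \eqref{eq:energy} and Lemma~\ref{lem:avg},
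\[
\|\bar g\|_{L^\infty_tL^1_x}\le C^{j+1}Y_j,\qquad\|\bar g(\cdot,\cdot+z)-\bar g\|_{L^1}\le C^{j+1}Y_j|z|^{1/N}.
\]
On $B_{j+1}\cap\{u_l>b_{j+1}\}$ we have $\bar g\ge2^{-j-2}\eta$. The averages of $\bar g$ over spatial balls of radius $r$ are at most $C^{j+1}Y_jr^{-n}$. This is below $2^{-j-3}\eta$ for $r=C_1^{j+1}Y_j^{1/n}$. Chebyshev's inequality then gives
\[
Y_{j+1}\le C_2^{j+1}\,Y_j^{1+\frac1{nN}} .
\]
Hence $Y_j\to0$ if $Y_0$ is small, which is the case for large $l$. So $u_l\le b+2\eta$ in $\frac12B$. For lower bounds, consider $-u_l$.
\end{proof}

\end{document}
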